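\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{deef}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fs}{\mathfrak s}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}

\title[Real potentials with few resonances]{On real potentials with few scattering resonances in odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N_V(t)$ count the resonances of $-\Delta+V$ on $\R^n$, $n$ odd, in the disc of radius $t$. Zworski conjectured that $N_V(t)\geq ct^n$ for large $t$ whenever $V\neq0$ is real, bounded and compactly supported. We disprove this in every odd dimension $n\geq3$. For some $\kappa>0$, a Baire generic smooth real potential supported in a ball has $N_V(t)=o(t^{n-\kappa})$ along a sequence $t\to\infty$. The proof reduces the scattering matrix to a holomorphic family of operators on a sphere. A small oscillating potential makes this family almost singular at all frequencies in a large region, and a still smaller one then moves the zeros of its determinant.
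\end{abstract}
\maketitle

\section{Introduction}

Let $n$ be odd and let $V\in L^\infty(\R^n)$ have compact support. The resolvent $(-\Delta+V-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from the upper half-plane to $\C$. Its poles are the \emph{resonances} of $V$. We write $N_V(t)$ for the number of resonances with $|\lambda|\leq t$, counted with multiplicity. See \cite{DZ,Zsurvey} for background.

Zworski proved that $N_V(t)\leq Ct^n$ for $t\geq1$ \cite{Zupper}. He also obtained asymptotics of this order for $n=1$ \cite{Z1} and for radial potentials with a jump at the boundary of their support \cite{Zradial}. For $n\geq3$, Christiansen \cite{Chr} found complex potentials without resonances. For real potentials the upper bound was expected to be attained \cite[Conjecture 1]{Zsurvey}:

\begin{conj}\label{conj}
If $V\in L^\infty_{\rm comp}(\R^n)$ is real and non-zero, $n$ odd, then $N_V(t)\geq ct^n$ for some $c>0$ and all large $t$.
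\end{conj}

For $n\geq3$, lower bounds of order $t^{n-1}$ are known for potentials of one sign which are bounded away from zero on a ball \cite{LP,Vasy}. For all smooth real $V\neq0$ one has $\limsup N_V(t)/t>0$ \cite{SB}. The results for typical potentials support the conjecture. Christiansen and Hislop \cite{CH} showed that $N_V$ generically has order of growth $n$. Dinh and Vu \cite{DV} proved $N_V(t)\sim ct^n$ outside a pluripolar subset of suitable analytic families. Recently Cunningham \cite{Cun} showed that for Baire generic bounded potentials in a ball, the integrated counting function attains the optimal constant along a sequence of radii.

We show that the conjecture is nevertheless false. For a closed ball $X\subset\R^n$, let $C^\infty_X$ be the Fr\'echet space of real smooth functions on $\R^n$ supported in $X$.

\begin{thm}\label{main}
Let $n\geq3$ be odd. There is $\kappa=\kappa(n)>0$ such that the following holds for every closed ball $X$.
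\begin{enumerate}
\item[a)] The potentials $V\in C_X^\infty$ with
$$\liminf_{t\to\infty}\frac{N_V(t)}{t^{n-\kappa}}=0$$
contain a dense $G_\delta$ subset of $C^\infty_X$. In particular, Conjecture \ref{conj} fails in dimension $n$.
\item[b)] For every $V$ in a dense subspace of $C^\infty_X$ there are $W_t\in C_X^\infty$, with $W_t\to0$ as $t\to\infty$, such that $N_{V+W_t}(t)\leq t^{n-2\kappa}$ for all large $t$.
\end{enumerate}
\end{thm}

\begin{remark}
Theorem \ref{main} concerns the lower limit, so it is compatible with \cite{CH,Cun}. It does not decide whether $\limsup N_V(t)/t^n>0$ for every real $V\neq0$. We have not tried to optimize $\kappa$.
\end{remark}

\begin{remark}
Our reduction to a sphere resembles the method that Gimperlein and Goffeng \cite{GG} used for the magnitude function. They transfer a problem in odd-dimensional space to a holomorphic matrix of operators on a hypersurface. They compute this matrix by a symbol expansion in a large parameter, and obtain a meromorphic function by inverting one of its blocks. Our reduction runs in the opposite direction. We prescribe the operator on the hypersurface, and invert a symbol expansion to find a potential that produces it. The meromorphic function obtained by inverting a block is then at our disposal.
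\end{remark}

\begin{remark}
Several other ingredients have precedents. The effective action of an oscillating potential through its second Born term is studied in \cite{DVW,Drouot}. The matrix $\mathsf K$ in Subsection \ref{pencil} is a version of Kronecker's singular pencil. Assigning zeros by perturbing an identically vanishing determinant is an idea from control theory \cite{Wang}. Small random perturbations were used to control resonance determinants in \cite{Sj}, and we estimate them with fractional moments in the spirit of \cite{AM}. The effect of Gevrey regularity on resonances goes back to \cite{Good}.
\end{remark}

\subsection*{Outlook}
The following questions remain:
\begin{enumerate}
\item[A)] Is there a real compactly supported $V\neq0$ with $N_V(t)=o(t^n)$?
\item[B)] How small can $\liminf\log N_V(t)/\log t$ be?
\item[C)] Does Conjecture \ref{conj} hold for $V\geq0$?
\end{enumerate}

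\subsection*{Contents of the paper}
Section \ref{s2} reduces Theorem \ref{main} to an upper bound for the scattering determinant. In Section \ref{s3} we add a potential near a sphere. This reduces the determinant to that of a finite block matrix with one singular diagonal block. The other diagonal block has a determinant $F$ with well separated zeros. Section \ref{s4} constructs a meromorphic function $\Theta$, with poles among these zeros, such that $F\Theta$ grows slowly in a smaller half-disc. In Section \ref{s5} we couple the two blocks so that the determinant becomes a controlled multiple of $F\Theta$. The computational proofs are in the appendix.

\smallskip
\noindent\emph{Notation:} $S$ is the unit sphere, $H_l\subset L^2(S)$ is the space of spherical harmonics of degree $l$, $d_l=\dim H_l$ and $\nu=l+\frac n2-1$. All pairings and transposes are bilinear. Constants $c,C>0$ may change from line to line.

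\section{Resonances and the scattering determinant}\label{s2}

\subsection{The scattering determinant}
We put $\lambda=iR$, $G_V=(R^2-\Delta+V)^{-1}$ and $T_V=V-VG_VV$. Define
$$\cE g(x)=\big(\pi(2\pi)^{-n}R^{n-2}\big)^{1/2}\int_Se^{Rx\cdot\omega}g(\omega)\,d\omega,\qquad K_V=\cE^TT_V\cE .$$
For $Y\in H_l$ one has $\cE Y(x)=\sqrt\pi\,|x|^{1-n/2}I_\nu(R|x|)Y(x/|x|)$.

We use the following facts from \cite[Chapter 3]{DZ}. For $\Re R\geq0$ and $\chi\in C_c^\infty$,
\begin{equation}\label{free}
\|\chi G_0\chi\|_{L^2\to L^2}\leq C(1+|R|)^{-1}.
\end{equation}
The determinant of the scattering matrix is
$$\fs_V(R)=\det(1+\mathsf JK_V(R)),\qquad \mathsf Jg(\omega)=\pm g(-\omega),$$
where the sign depends only on $n$. For real $V$, it has modulus one on $i\R$. Outside a disc determined by $\|V\|_\infty$ and $\supp V$, the resonances are the points $-iR$ with $\Re R>0$ and $\fs_V(R)=0$, with multiplicity. Finally, the resonances are among the zeros of an entire Fredholm determinant depending continuously on $V$. Thus $N_V(t)$ is locally bounded in $V$ for fixed $t$.

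\begin{lem}\label{jensen}
Let $V$ be real, bounded and supported in $\{|x|\leq2\}$. For all such potentials $V'$ in an $L^\infty$-neighborhood of $V$, and uniformly for large $|R|$ and $t$,
\begin{align}
\log|\fs_{V'}(R)|&\leq C|R|^{n-1}(\Re R+\log|R|),\qquad \Re R\geq0,\label{trivial}\\
N_{V'}(t/e)&\leq\sup_{|R|=t,\ \Re R\geq0}\log_+|\fs_{V'}(R)|+Ct^{n-1}.\label{count}
\end{align}
\end{lem}

\begin{proof}
By \eqref{free}, $\|T_{V'}\|\leq C$ for $|R|\geq R_0$. The map $\cE:H_l\to L^2(|x|\leq2)$ has norm at most $C|R|^ne^{2\Re R}$. Its norm is at most $e^{-l}$ for $l\geq C|R|$, because
\begin{equation}\label{factorial}
|I_\nu(\zeta)|\leq(|\zeta|/2)^\nu e^{|\Re\zeta|}/\Gamma(\nu+1).
\end{equation}
Weyl's inequality for determinants gives \eqref{trivial}.

On $i\R$, Stone's formula and \eqref{free} give $\|K_{V'}\|\leq C/|R|$. Hence $\fs_{V'}$ has a continuous argument of size $O(|R|^{n-1})$ on each imaginary half-axis, for $|R|\geq R_0$ with $R_0$ large. Choose $R_0$ so that $\fs_V\neq0$ on the half-circle $|R|=R_0$. Apply the argument principle in half-annuli and integrate in the outer radius, as in \cite{Froese}. This gives, uniformly for $V'$ near $V$,
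$$\int_{R_0}^t\frac{N_{V'}(s)-N_{V'}(R_0)}s\,ds=\frac1{2\pi}\int_{-\pi/2}^{\pi/2}\log|\fs_{V'}(te^{i\theta})|\,d\theta+O(t^{n-1}),$$
which implies \eqref{count}.
\end{proof}

\subsection{Parameters and partial waves}
Fix $\beta>0$, sufficiently small in terms of $n$. In exponents of the form $C\beta$, the constant depends only on $n$. Until Subsection \ref{end}, $V$ is a fixed real function of Gevrey order $(1-\beta/2)^{-1}$, supported in $\{|x|\leq1-3\delta\}$, where $0<\delta<\frac14$. For a large parameter $r$ put
\begin{gather*}
r_0=r^{1-8\beta},\quad l_1=r^{1-9\beta},\quad r_1=r^{1-10\beta},\quad L=r^{1-11\beta},\quad M=r^{1-30\beta},\\
p=\lceil r^{2/3}\rceil,\quad l_\infty=\lceil C_0r\rceil,\quad B=\exp(r^{0.72}),\quad\mu=\exp(-r^{0.73}),\quad z=R^2/r^2,
\end{gather*}
where $C_0$ is a large constant. Our aim is to bound the determinant on $|R|=r_0$. We work in the decreasing family of Jordan domains
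$$\Omega_a=\{R:\ \Re R>L+aM,\quad r_1+aM<|R|<4r-aM\},\qquad1\leq a\leq20 .$$
Cut-off functions between these domains are symmetric under conjugation and vary on the scale $M$. On $\Omega_1$,
\begin{equation}\label{zR}
|z|<16,\qquad|z(R)-z(R')|\geq2Lr^{-2}|R-R'|.
\end{equation}

We write $f\lesssim g$, or $f=\cO(g)$, if $|f|\leq B^Cg$. The symbol $O$ keeps its usual meaning. A quantity is \emph{negligible} if it is $\cO(\exp(-r^{0.74}))$. Thus every positive power of $\mu$ absorbs the factors $B^C$, and negligible quantities are smaller than every power of $\mu$.

Let $U$ and $\cN$ be the operators acting on $H_l$ by
$$U_l=\sqrt\pi e^{-L}I_\nu(R)\neq0,\qquad\cN_l=\max(1,|U_l|).$$
Put $h_l=2\log|U_l|$, a harmonic function on $\Re R>0$. We measure a matrix $A$ and its inverse by
$$\|A\|_\cN=\|\cN^{-1}A\cN^{-1}\|,\qquad\|A^{-1}\|^\cN=\|\cN A^{-1}\cN\|.$$
The next two lemmas are proved in Subsections \ref{a1} and \ref{a2}.

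\begin{lem}\label{bessel}
Let $\Re R\geq L/4$, $|R|\leq5r$ and $l\leq l_\infty$.
\begin{enumerate}
\item[a)] $I_\nu'/I_\nu=R^{-1}(R^2+\nu^2)^{1/2}+O(r^{-1+C\beta})$. Moreover $c(L/r)^{1/2}\leq|\nabla h_l|\leq r^{C\beta}$ and $|\nabla^2h_l|\leq r^{-1+C\beta}$. If $l\leq|R|/2$, then $c\leq|\nabla h_l|\leq C$.
\item[b)] $|h_l-h_{l+1}|\leq C\log r$, $\ h_0\geq2(\Re R-L)-C\log r$, and $h_l\leq2\Re R$.
\item[c)] If $h_l(R)\geq0$, then $l\leq C|R|$. If also $l\geq l_1$ and $|R|\leq4r$, then $\Re R>L+20M$.
\end{enumerate}
\end{lem}

By b), $|U_p|\geq e^{M/2}$ on $\Omega_1$.

\begin{lem}\label{KV}
On $\Omega_1$ we have $\|K_V\|_\cN\leq\frac1{10}$. The rows and columns of $\mathsf J+K_V$ belonging to $H_p$ are negligible in $\|\cdot\|_\cN$.
\end{lem}

\section{Reduction to a sphere}\label{s3}

\subsection{The boundary operators}
Put $\Delta_p=\Delta_S+p(p+n-2)$ and $H'=\bigoplus_{l\leq l_\infty,\,l\neq p}H_l$. Then $\Delta_p$ vanishes on $H_p$, and its inverse on $H'$ has norm at most one.

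Let $(Y_a)_{a\geq0}$ be a real orthonormal basis of $H_p$, viewed as homogeneous harmonic polynomials. For $u$ on $S$, apply $Y_a(\partial)$ to $|x|^pu(x/|x|)$ and restrict to $S$. After division by a constant independent of $a$, this defines differential operators $D_a$ of order $p$ with $D_aY_b=\delta_{ab}$. The map $u\mapsto\sum_aY_a\int_SD_au$ commutes with rotations. By Schur's lemma it vanishes on $H_l$ for $l\neq p$, so $D_a^T1=|S|Y_a$.

\begin{deef}
An \emph{admissible operator} is a differential operator on $S$ of the form
$$P(z)=\frac1{|S|}\sum_{a,b}Z_{ab}D_a^TD_b+\sum_a\big(\Delta_pv^{(a)}D_a+D_a^Tv^{(a)}\Delta_p\big)+\Delta_p\xi\Delta_p .$$
Here $Z_{ab}=Z_{ba}$, $v^{(a)}$ and $\xi$ are polynomials in $z$ of degree at most $2p$. The coefficients of $Z_{ab}$ are real numbers. Those of $v^{(a)}$ and $\xi$ are real spherical polynomials of degree at most $2l_\infty$, acting by multiplication. All coefficients are bounded by $B^{-1}$.
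\end{deef}

The point of this form is the identity
\begin{equation}\label{ports}
PY_b=\sum_aZ_{ab}Y_a+\Delta_pv^{(b)} .
\end{equation}
On $H_p\oplus H'$, the norm of $P$ is at most $r^{Cp}\leq B$ times the size of its coefficients.

\begin{thm}\label{realize}
For every admissible $P$ there is a real $W\in C_c^\infty(\R^n)$, supported in $\{|x|\leq1+2r^{-2}\}$, with the following properties.
\begin{enumerate}
\item[a)] $W\to0$ in $C^\infty$ as $r\to\infty$, uniformly in $P$.
\item[b)] On $\Omega_1$ we have $|\fs_{V+W}|\leq2|\det\mathsf M|$, where $\mathsf M(R)$ is a symmetric matrix on $H_p\oplus H'$. It is holomorphic in $R$, real for real $R$, and continuous in $P$.
\item[c)] Up to an error negligible in $\|\cdot\|_\cN$, the matrix $\mathsf M$ is the compression of
$$\mathsf J+K_V+U(\mathsf T+P(z))U .$$
Here $\mathsf T(R)$ is holomorphic, real for real $R$, independent of $P$ and scalar on each $H_l$. It satisfies $\|\mathsf T\|\lesssim1$ and is negligible on $H_p$.
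\end{enumerate}
\end{thm}

The proof is a symbol computation, given in Subsection \ref{a3}.

\subsection{A singular block}\label{pencil}
Put $Q=10^{-4}p^2$, $\varphi(z)=Q|z|^2/2$ and
$$X_i(z)=\big(Q^{ip}/(ip)!\big)^{1/2}z^{ip},\qquad0\leq i\leq p .$$
For $|z|\leq16$ we have
\begin{equation}\label{Xsize}
e^\varphi\lesssim\max_i|X_i|\leq e^\varphi .
\end{equation}
Indeed, the largest term of the series for $e^{2\varphi}$ is at least $r^{-C}e^{2\varphi}$ and has index less than $p^2$. Rounding this index down to a multiple of $p$ costs at most $r^{Cp}$.

Write $X_{i+1}=\varpi_iz^pX_i$. The numbers $\varpi_i>0$ decrease with $i$. Define $\mathsf L:\C^{p+1}\to\C^p$ by $(\mathsf Lx)_i=x_{i+1}-\varpi_iz^px_i$. As $d_p\geq2p+1$, we may set
$$\mathsf K(z)=\begin{pmatrix}0&\mathsf L^T\\ \mathsf L&0\end{pmatrix}\oplus\mathrm{id}\quad\text{on }H_p,\qquad \mathsf X=(X_0,\dots,X_p,0,\dots,0).$$
Then $\mathsf K\mathsf X=0$ for all $z$.

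Let $i$ maximize $|X_i(z)|$, and let $\mathsf K^{(i)}$ be $\mathsf K$ without its $i$-th row and column. We have $|\varpi_jz^p|\leq1$ for $j\geq i$, and $|\varpi_jz^p|\geq1$ for $j<i$. Solving $\mathsf Lx=y$, $x_i=0$ recursively in both directions from $i$ gives
\begin{equation}\label{Kinv}
\|(\mathsf K^{(i)})^{-1}\|\leq p,\qquad\det\mathsf K^{(i)}=(-1)^pX_i^2 .
\end{equation}

\subsection{The reference determinant}
Put $w=B^{-2}$ and take $Z=w\mathsf K$, $v^{(a)}=0$. Let $A(R)$ be the compression of $\mathsf J+K_V+U(\mathsf T+P)U$ to $H'$. It depends on $\xi$, which we now choose. Set
$$F(R)=\det A(R),\qquad\cU(R)=\sum_{l\leq l_\infty}d_l\max(h_l(R),0).$$
By Lemma \ref{KV}, for a sufficiently large constant $C_1$,
\begin{equation}\label{weak}
\begin{gathered}\text{the compression of $A$ to any sum of spaces $H_l$ with $|U_l|\leq B^{-C_1}$}\\ \text{has an inverse of norm at most $2$.}\end{gathered}
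\end{equation}

\begin{prop}\label{reference}
One can choose $\xi$ and $\epsilon=B^{-C}$ so that the following holds.
\begin{enumerate}
\item[a)] For each zero $R_j\in\Omega_2$ of $F$ we have $F'(R_j)\neq0$, and $F(R)=(1+o(1))F'(R_j)(R-R_j)$ for $|R-R_j|\leq100\epsilon$.
\item[b)] At points of $\Omega_3$ at distance at least $\epsilon/4$ from the zeros,
$$\|A^{-1}\|^\cN\lesssim1,\qquad\big|\log|F|-\cU\big|\leq r^{n-0.27}.$$
\end{enumerate}
\end{prop}

\begin{proof}
Choose $r^C$ points $y\in S$ such that the supremum of any spherical polynomial of degree at most $l_\infty$ is at most twice its maximum at these points. Let $k_y$ be the reproducing kernel at $y$ for degree at most $2l_\infty$. Take $\xi=\sum_y\xi_yk_y$ with $\xi_y=\xi_y^0+\xi_y^1z$, where the $\xi_y^i$ are independent and uniform in $[-w,w]$. The contribution of $\xi$ to $A$ is $\sum\xi_ye_ye_y^T$, where $e_y\cdot g=(\Delta_pUg)(y)$. So $F$ is affine in each $\xi_y$. We work within distance $1$ of $\Omega_2$.

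\emph{Step 1: an envelope for $F$.}
For complex $\zeta_y$ with $|\zeta_y|\leq1$, let $A_\zeta=A+\sum\zeta_ye_ye_y^T$. Then $\|A_\zeta\|_\cN\lesssim1$. Cauchy's estimate on discs of radius $1/r$ gives $\|\partial_RA_\zeta\|_\cN\lesssim1$. If $A_\zeta$ is invertible, put $g_{yy'}=e_y\cdot A_\zeta^{-1}e_{y'}$. These numbers control $UA_\zeta^{-1}U$, and hence the block of $\cN A_\zeta^{-1}\cN$ on which $|U_l|>B^{-C_1}$. Property \eqref{weak} also holds for $A_\zeta$, so block inversion gives
\begin{equation}\label{ginv}
\|A_\zeta^{-1}\|^\cN\lesssim1+\max_{y,y'}|g_{yy'}| .
\end{equation}

Put $\tau=\epsilon^{0.17}$. Until Step 3 is complete, the constants in $\lesssim$ are independent of $\epsilon$. Define
$$F^*(R)=\max_\zeta|\det A_\zeta(R)|\exp\Big(-\tau^{-1}\sum_y|\zeta_y|\Big),$$
with the maximum over all complex $\zeta$. It is positive, since $\sum e_ye_y^T$ is invertible. As the determinant is affine in each variable, a maximizer has $|\zeta_y|\leq\tau$.

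The first and mixed second $\zeta$-derivatives of $\det A_\zeta$, divided by $\det A_\zeta$, are $g_{yy}$ and $g_{yy}g_{y'y'}-g_{yy'}^2$. Cauchy's estimates therefore give
\begin{equation}\label{gest}
|g_{yy'}|\leq C/\tau\ \text{ at a maximizer},\qquad|g_{yy'}|\leq CF^*/(\tau|F|)\ \text{ at }\zeta=0 .
\end{equation}
At a maximizer we thus have $\|A_\zeta^{-1}\|^\cN\lesssim1/\tau$. This bounds both $\partial_R\log\det A_\zeta$ and the singular values of $\cN^{-1}A_\zeta\cN^{-1}$. Since $\dim H'\leq Cr^{n-1}$ and $d_ph_p\leq r^{n-1}$, we obtain
\begin{equation}\label{envelope}
F^*(R')\geq\tfrac12F^*(R)\ \text{ if }|R'-R|\leq\tau B^{-C},\qquad|\log F^*-\cU|\leq Cr^{n-1}\log(B/\tau).
\end{equation}

\emph{Step 2: moments.}
We have $F^*\leq\sum_I\tau^{|I|}|\partial^IF|$, where $I$ runs over the sets of points $y$ and $\partial^I=\prod_{y\in I}\partial_{\xi_y}$. For $I=\{y_1,\dots,y_k\}$, write $\partial^IF/F$ as the product of the quotients of successive derivatives. Unless the product vanishes, its $i$-th factor is $(\xi_{y_i}-f_i)^{-1}$, with $f_i$ independent of $\xi_{y_1},\dots,\xi_{y_i}$. Integrating first in $\xi_y^0$ and then in $\xi_y^1$ gives, uniformly in $f\in\C$,
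$$\mathbb E|\xi_y-f|^{-0.95}\leq Cw^{-0.95},\qquad\mathbb E|\xi_y-f|^{-3/2}\leq Cw^{-3/2}|\Im z|^{-1/2}.$$
Integrate in $\xi_{y_1},\xi_{y_2},\dots$ in this order and sum over $I$. Use subadditivity for the exponent $0.95$ and Minkowski's inequality for $3/2$. As $0.17>1/6$, for $\epsilon=B^{-C}$ with $C$ large we get
$$\mathbb E(F^*/|F|)^{0.95}\leq C\ \text{ for all }R,\qquad\mathbb E(F^*/|F|)^{3/2}\leq C\ \text{ if }|\Im R|\geq\epsilon^{1/2}.$$
Consider a square grid of mesh $\epsilon$. The probability that $|F|<\epsilon^{1.65}F^*$ at some grid point is at most
$$r^C\big(\epsilon^{-3/2+1.65\cdot0.95}+\epsilon^{-2+1.65\cdot1.5}\big)<1 .$$
Fix $\xi$ outside this event.

\emph{Step 3: the zeros.}
By \eqref{envelope} and Cauchy's estimate, $\epsilon^2|F''|\lesssim\epsilon^{1.66}F^*$. Taylor's formula at the nearest grid point gives
$$|F|+\epsilon|F'|\geq c\epsilon^{1.65}F^*\quad\text{on }\Omega_2 .$$
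At a zero, this and the bound on $F''$ prove a). If $|F(R)|\leq c'\epsilon^{1.65}F^*(R)$ with $c'$ small, Rouch\'e's theorem gives a zero at distance less than $\epsilon/4$ from $R$. So b) follows from \eqref{ginv}, \eqref{gest} and \eqref{envelope}.
\end{proof}

We fix this $\xi$. A point is called \emph{regular} if its distance from all $R_j$ is at least $\epsilon$. Since $A$ is symmetric and the zeros are simple, for $R_j\in\Omega_4$ we have
\begin{equation}\label{resA}
\Res_{R_j}A^{-1}=\gamma_j\psi_j\psi_j^T,\qquad\|\cN\psi_j\|=1,\qquad|\gamma_j|^{\pm1}\lesssim1 .
\end{equation}
The upper bound on $\gamma_j$ follows from b), and the lower bound from $\gamma_j\,\psi_j\cdot A'(R_j)\psi_j=1$. We choose conjugate data at conjugate zeros, and real data at real zeros.

\section{A meromorphic cut-off function}\label{s4}

Put $E=r^{n-0.03}$. The aim of this section is the following result.

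\begin{prop}\label{theta}
There is a meromorphic function $\Theta$ on $\Omega_6$, with $\Theta(\bar R)=\overline{\Theta(R)}$, whose poles are simple and lie among the non-real $R_j$. At regular points it satisfies:
\begin{enumerate}
\item[a)] $|\Theta|\lesssim1$;
\item[b)] $|\Theta-1|\leq e^{-E/2}$ outside $\Omega_{12}$;
\item[c)] $\log|F\Theta|\leq Cr^{-\beta}r_0^n$ for $|R|\leq2r_0$.
\end{enumerate}
\end{prop}

\subsection{The density of the zeros}
Let $u=\log|F|$. Let $\mathsf n$ be the part of the measure $\Delta u$ carried by the non-real zeros. Let $k\geq0$ be a standard radial mollifier on $\C$, supported in the disc of radius $\ell=r^{0.96}$. By Proposition \ref{reference}, the mean of $|u-\cU|$ over any unit square well inside $\Omega_3$ is $O(r^{n-0.27})$. Since $|\nabla\cU|\leq r^{n-1+C\beta}$,
\begin{equation}\label{moll}
0\leq k*u-u\leq E\quad\text{at regular points of }\Omega_4 .
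\end{equation}

\begin{lem}\label{density}
There is a smooth function $\Phi\geq0$, supported in $\Omega_{16}$, such that on $\Omega_5$
$$k*\mathsf n\geq r^{n-2.01},\qquad k*\mathsf n\geq\Delta\Phi,\qquad\cU-\Phi\leq Cr^{-\beta}r_0^n\ \text{ for }|R|\leq2r_0 .$$
\end{lem}

\begin{proof}
We first bound the number of real zeros in $\Omega_4$. Write $R=x+iy$. Test $\Delta u$ against a product cut-off which equals one on $\R\cap\Omega_4$, varies on the scale $M$ in $x$, and has width $r^{0.87}$ in $y$. The term $u-\cU$ contributes $O(r^{n-0.14})$. The $h_l$ are even in $y$, so Lemma \ref{bessel}a) gives $|\cU(x+iy)-\cU(x)|\leq r^{n-2+C\beta}y^2$. Together with $0\leq\cU\leq Cr^n$, this shows that $\cU$ contributes at most $r^{n-0.13+C\beta}$. There are thus at most $r^{n-0.12}$ real zeros. Consequently $k*\mathsf n=k*\Delta\cU+O(r^{n-2.04})$ on $\Omega_5$.

Let $k'(R)=\frac2{\pi r}\log_+(\sqrt r/|R|)$, which has integral one, and put $\mathsf d=k'*\Delta\cU$. We have $|k*k'-k|\leq C\sqrt r\,\ell^{-3}$. Discs of radius $2\ell$ have $\Delta\cU$-mass $O(r^n)$. Hence
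\begin{equation}\label{dens1}
k*\mathsf n=k*\mathsf d+O(r^{n-2.04}),\qquad k*\Delta\cU=k*\mathsf d+O(r^{n-2.04}).
\end{equation}

By Jensen's formula, $r\mathsf d(R)/4$ is the mean of $\cU-\cU(R)$ over the circle of radius $\sqrt r$ about $R$. Each $l$ contributes a non-negative amount. For $R\in\Omega_2$ let $l(R)$ be the largest $l$ with $h_l(R)\geq0$, and let $\gamma=\min_{l\leq l(R)}|\nabla h_l(R)|$. By Lemma \ref{bessel},
$$cM/\log r\leq l(R)<l_\infty,\qquad|h_l(R)|\leq C(1+|l-l(R)|)\log r .$$
For $l\leq l(R)$, harmonicity shows that the mean of $|h_l|$ over the circle is at least $c\gamma\sqrt r$. So each $l$ with $0\leq l(R)-l\leq c'\gamma\sqrt r/\log r$ contributes at least $cd_l\gamma\sqrt r$. We obtain
\begin{equation}\label{dens2}
\mathsf d(R)\geq c\gamma^2l(R)^{n-2}/\log r\geq r^{n-2-C\beta}.
\end{equation}
With \eqref{dens1}, this proves the first inequality.

By Lemma \ref{bessel}c) we can choose $l_2=Cr_0$ such that $h_l<0$ for $l>l_2$ and $|R|\leq2r_0$. Let $\chi_1$ be a radial cut-off on the scale $r$, equal to $1$ for $|R|\leq r$ and to $0$ for $|R|\geq2r$. Put
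$$\cU_1=(1-r^{-\beta})\sum_{l_1\leq l\leq l_2}d_l\max(h_l,0),\qquad\Phi=k*(\chi_1\cU_1).$$
Lemma \ref{bessel}c) gives the support property. For $|R|\leq2r_0$,
$$\cU-\Phi\leq Cl_1^{n-1}r_0+Cr^{-\beta}r_0^n+E\leq Cr^{-\beta}r_0^n .$$
The commutator $[\Delta,\chi_1]\cU_1$ is supported in $r\leq|R|\leq2r$, where it is bounded by $Cr^{-1}\min(l(R),l_2)^{n-1}$. We compare it with \eqref{dens2}. If $l(R)\leq r/2$, then $\gamma\geq c$, and the quotient by $\mathsf d$ is at most $Cr^{-8\beta}\log r$. Otherwise $\gamma^2\geq cL/r$, and the quotient is at most
$$C(r/L)(l_2/r)^{n-1}\log r\leq Cr^{-5\beta}\log r,$$
because $n\geq3$. Therefore
$$\Delta\Phi\leq(1-r^{-\beta})\,k*\Delta\cU+\tfrac14r^{-\beta}\,k*\mathsf d .$$
By \eqref{dens1} and \eqref{dens2}, the right side is at most $k*\mathsf n$.
\end{proof}

\subsection{Proof of Proposition \ref{theta}}
Choose a cut-off $0\leq\chi_2\leq1$, supported in $\Omega_{12}\setminus\Omega_{15}$ and equal to one on $\Omega_{13}\setminus\Omega_{14}$. Put $\vartheta=\exp(-n\chi_2\log r)$. This function changes by a factor of at most $2$ over distances $\ell$, and $|\Delta\vartheta|\leq C\vartheta M^{-2}\log^2r$.

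Let $\mathsf g=\frac1{2\pi}(k*\log|\cdot|-\log|\cdot|)$. Then $\mathsf g\geq0$ is supported in the disc of radius $\ell$, and $\Delta\mathsf g=k-\delta_0$. On $\Omega_5$ define
$$u_*=u+\mathsf g*(\vartheta\mathsf n)-\Phi-3E\vartheta .$$
Since $\vartheta\mathsf n\leq\Delta u$,
$$\Delta u_*\geq k*(\vartheta\mathsf n)-\Delta\Phi-3E\Delta\vartheta .$$
Near $\supp\Phi$ we have $\vartheta=1$, and the right side is non-negative by Lemma \ref{density}. Elsewhere it is at least $\vartheta(\frac12r^{n-2.01}-CEM^{-2}\log^2r)>0$. So $u_*$ is subharmonic. Moreover $\mathsf g*(\vartheta\mathsf n)\leq2\vartheta(k*u-u)$, and \eqref{moll} gives
\begin{equation}\label{ustar}
u-u_*\geq\Phi+E\vartheta\ \text{ at regular points},\qquad u-u_*\leq3\ \text{ on }\Omega_{13}\setminus\Omega_{14}.
\end{equation}
Like \eqref{moll}, the first inequality remains valid at distance at least $\epsilon/4$ from the zeros.

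Let $\chi_3$ equal $1$ outside $\Omega_{13}$ and $0$ on $\Omega_{14}$. H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} gives a solution of $\bar\partial f=F\bar\partial\chi_3$ on $\Omega_5$ with
$$\int|f|^2e^{-2u_*}(1+|R|^2)^{-2}\leq\int|F\bar\partial\chi_3|^2e^{-2u_*}.$$
The function $\Theta=\chi_3-f/F$ is meromorphic, with at most simple poles at the $R_j$, and
$$\int_{\Omega_5}|\Theta-\chi_3|^2e^{2(u-u_*)}\leq r^C .$$
Near a real zero, $u-u_*$ is bounded. There $\Theta$ is square integrable, so it has no pole. The mean value inequality on discs of radius $\epsilon/2$, together with \eqref{ustar}, gives b) and $|\Theta|\lesssim e^{-\Phi}$. This implies a). It also implies c), by Proposition \ref{reference}b) and Lemma \ref{density}. Finally, average $\Theta$ with $\overline{\Theta(\bar R)}$. \qed

\section{Moving the resonances}\label{s5}

Fix a piecewise smooth Jordan curve $\Gamma\subset\Omega_7\setminus\Omega_8$ which encloses $\Omega_8$. We take it symmetric under conjugation, of length $O(r)$, and at distance at least $4\epsilon$ from the zeros of $F$. From now on $R_j$ runs over the zeros inside $\Gamma$, and $z_j=z(R_j)$. There are at most $r^C$ of them, by Proposition \ref{reference} and Jensen's formula.

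\subsection{Polynomial interpolation}
For $q=1,2$, let $\mathcal P_q$ be the space of polynomials $f=\sum f_jz^j$ of degree less than $qp^2$, with norm $\|f\|=\max_j|f_j|(j!/(qQ)^j)^{1/2}$. Then $|f|\leq r^C\|f\|e^{q\varphi}$. We use the truncated Fock projection
$$\Pi_qf(z)=\frac{qQ}\pi\int\sum_{j<qp^2}\frac{(qQz\bar\zeta)^j}{j!}f(\zeta)e^{-qQ|\zeta|^2}\,dA(\zeta).$$

\begin{lem}\label{fock}
Let $f\in C^1$ be supported in $\{|z|\leq16\}$, with $|f|\leq e^{q\varphi}$. Then $\|\Pi_qf\|\leq r^C$, and for $|z|\leq16$
$$|f-\Pi_qf|(z)\,e^{-q\varphi(z)}\leq e^{-Q}+\int|\bar\partial f(\zeta)|e^{-q\varphi(\zeta)}\frac{e^{-Q|z-\zeta|^2/2}}{|z-\zeta|}\,dA(\zeta).$$
\end{lem}

\begin{proof}
The first bound follows from $((qQ)^j/j!)^{1/2}|\zeta|^j\leq e^{q\varphi(\zeta)}$. Since $|Qz\zeta|\leq0.03p^2$, completing the exponential series changes $\Pi_qf$ by less than $e^{-Q}$. Now apply the Cauchy--Pompeiu formula to $\zeta\mapsto f(\zeta)e^{qQ(z-\zeta)\bar\zeta}$ at $\zeta=z$.
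\end{proof}

Put $\varrho=r^{0.715}$. By \eqref{zR}, $e^{-Q|z-z'|^2/2}$ is negligible when $|R-R'|\geq\varrho/2$.

\begin{lem}\label{dual}
There are $H'$-valued polynomials $v_j\in\mathcal P_1\otimes H'$, with $\|v_j\|\lesssim1$, such that for all $i,j$
$$e^{-\varphi(z_i)}\,\psi_i\cdot U(R_i)\Delta_pv_j(z_i)-\delta_{ij}\quad\text{is negligible.}$$
They can be chosen conjugate for conjugate zeros, and real for real zeros.
\end{lem}

\begin{proof}
On the disc $|R-R_j|\leq\varrho$, each $|U_l|$ changes by a factor of at most $B$. Let $I$ be the sum of the spaces $H_l\subset H'$ with $|U_l(R_j)|\geq B^{-C_1-1}$. By \eqref{weak}, the Schur complement $A_I$ of $A$ on $I$ is holomorphic on this disc, with $\|A_I\|_\cN\lesssim1$. Let $\psi_i^I$ be the component of $\psi_i$ in $I$. For $R_i$ in the disc we have $A_I(R_i)\psi_i^I=0$. Hence
$$y_j(R)=\gamma_j\frac{A_I(R)\psi_j^I}{R-R_j}\in I$$
is holomorphic, and $\|U^{-1}y_j\|\lesssim1$. Symmetry of $A_I$ gives $\psi_i\cdot y_j(R_i)=0$ for $i\neq j$. The residue of $A_I^{-1}$ at $R_j$ is $\gamma_j\psi_j^I(\psi_j^I)^T$, so $\psi_j\cdot y_j(R_j)=1$.

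Multiply
$$\Delta_p^{-1}U^{-1}y_j\,\exp\big(Qz\bar z_j-Q|z_j|^2/2\big)=\cO\big(e^{\varphi(z)-Q|z-z_j|^2/2}\big)$$
by a radial cut-off in the disc which equals one for $|R-R_j|\leq\varrho/2$. The $\bar\partial$-derivative of the product is negligible relative to $e^\varphi$. Let $v_j$ be its image under $\Pi_1$, and apply Lemma \ref{fock}.
\end{proof}

\subsection{The coupled determinant}
Our parameters are numbers $\eta_j$ and a real polynomial $m\in\mathcal P_2$, subject to
\begin{equation}\label{box}
|\eta_j|\leq\mu,\qquad\|m\|\leq\mu^{3/2}.
\end{equation}
The $\eta_j$ are conjugate at conjugate zeros and real at real zeros. Grouping the monomials, write
$$v:=\sum_j\eta_jv_j=\sum_{a<p}v^{(a)}X_a,\qquad m=\sum_{a<p}m^{(a)}X_a^2,$$
with $\deg v^{(a)}<p$ and $\deg m^{(a)}<2p$. Put $v^{(a)}=m^{(a)}=0$ for $a\geq p$. By Stirling's formula, the coefficients are $\cO(\mu)$ and $\cO(\mu^{3/2})$, respectively.

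Apply Theorem \ref{realize} with these $v^{(a)}$, with $Z=w\mathsf K+\operatorname{diag}(m^{(a)})$, and with the fixed $\xi$. Divide the rows and columns of $\mathsf M$ belonging to $H_p$ by $U_p$, and call the result $\mathsf M'$. In norms for $\mathsf M'$, we replace $\cN$ by $1$ on $H_p$. By \eqref{ports} and Lemma \ref{KV}, up to negligible errors,
\begin{equation}\label{block}
\mathsf M'=\begin{pmatrix}Z&\mathsf v^T\\ \mathsf v&A+\cO(\mu)\end{pmatrix},\qquad\mathsf vY_a=U\Delta_pv^{(a)}.
\end{equation}
Put $c_*=(-1)^pw^{d_p-1}$.

\begin{lem}\label{sigma}
For each real $R_j$ there are real numbers $R_j'=R_j+\cO(\mu)$ and $\tilde\eta_j=\eta_j+\cO(\mu^2)$, continuous in the parameters, such that
$$\sigma(R)=\frac{\det\mathsf M'(R)}{c_*F(R)}\prod_{R_j\in\R}\frac{R-R_j}{R-R_j'}$$
has the following properties.
\begin{enumerate}
\item[a)] $\sigma=m+\cO(\mu^2e^{2\varphi})$ at regular points of $\Omega_6$.
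\item[b)] For non-real $R_j$, $\ \Res_{R_j}\sigma=-\gamma_je^{2\varphi(z_j)}\big(\eta_j^2+\cO(\mu^{5/2})\big)$.
\item[c)] If $R_j$ is real and $\tilde\eta_j=0$, then $\sigma$ is holomorphic for $|R-R_j|\leq2\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $i$ maximize $|X_i|$. Replace the basis vector $Y_i$ by $\mathsf X/X_i$, which does not change the determinant. Let $\mathsf B$ be $\mathsf M'$ without its $i$-th row and column. Then
\begin{equation}\label{schur}
\det\mathsf M'=\det\mathsf B\,\big(\alpha-b\cdot\mathsf B^{-1}b\big),\qquad\mathsf B=(w\mathsf K^{(i)})\oplus A+\cO(\mu),
\end{equation}
where $\alpha$ is the new diagonal entry and $b$ is the rest of its column. Use $\mathsf K\mathsf X=0$ in \eqref{block}. Up to negligible errors, $\alpha=m/X_i^2$ and the $H'$-component of $b$ is $U\Delta_pv/X_i$. The remaining component of $b$ is $\cO(\mu^{3/2})$.

At regular points, \eqref{Kinv} and Proposition \ref{reference} give $\mathsf B^{-1}=\cO(1)$ and
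\begin{equation}\label{detB}
\det\mathsf B=c_*X_i^2F\,(1+\cO(\mu)).
\end{equation}
With \eqref{Xsize}, this gives $\det\mathsf M'/(c_*F)=m+\cO(\mu^2e^{2\varphi})$.

On the disc $|R-R_j|\leq3\epsilon$, keep the index $i$ chosen at $R_j$. The bounds \eqref{Xsize} and \eqref{Kinv} persist up to a factor $2$. By \eqref{detB} and Rouch\'e's theorem, $\det\mathsf B$ has exactly one zero $R_j'$ in the disc. It satisfies $R_j'=R_j+\cO(\mu)$, and it is real if $R_j$ is real. Integrating $\mathsf B^{-1}$ around the disc and using \eqref{resA}, we find
$$\Res_{R_j'}\mathsf B^{-1}=\gamma_j(1+\cO(\mu))\psi_j'(\psi_j')^T,\qquad\psi_j'=(0,\psi_j)+\cO(\mu).$$
We normalize $\psi_j'$ by keeping the largest coordinate of $\cN\psi_j$ fixed. It is then continuous in the parameters, and real for real $R_j$. Put
$$\tilde\eta_j=e^{-\varphi(z_j)}(X_i\,b)(R_j')\cdot\psi_j' .$$
By Lemma \ref{dual}, $\tilde\eta_j=\eta_j+\cO(\mu^2)$. Letting $R\to R_j'$ in \eqref{schur} yields
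$$\det\mathsf M'(R_j')=-c_*F'(R_j)\gamma_je^{2\varphi(z_j)}\,\tilde\eta_j^2\,(1+\cO(\mu)).$$
This proves c). The product in the definition of $\sigma$ is $1+\cO(\mu)$ at regular points and near non-real zeros, which proves a). By the maximum principle, $\det\mathsf M'=\cO(\mu^{3/2}|c_*F'(R_j)|e^{2\varphi(z_j)})$ on the disc. Replacing $R_j'$ by $R_j$ in the last display therefore costs this quantity times $\cO(\mu)$. This proves b).
\end{proof}

\subsection{Choice of the parameters}

\begin{thm}\label{small}
For large $r$ there are parameters satisfying \eqref{box} for which
$$\log|\fs_{V+W}(R)|\leq Cr^{-\beta}r_0^n\qquad\text{for }|R|=r_0,\ \Re R\geq0 .$$
\end{thm}

\begin{proof}
Let $\mathcal C$ denote the Cauchy integral over $\Gamma$, and put $\rho=\mathcal C[\sigma/\Theta]$ inside $\Gamma$. By Proposition \ref{theta}b) we may push the contour outwards by $2\epsilon$. So $\rho$ is holomorphic up to $\Gamma$, with $|\rho|\leq e^{CQ}$. We shall arrange that $\sigma=\rho\Theta$.

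Let $\chi$ be a cut-off supported in $\Omega_9$ and equal to one on $\Omega_{10}$. Define
$$m_1=-\Pi_2\big(\chi(\rho-m)\big),\qquad t=\min\Big(1,\frac{\mu^3}{\sup_{\Omega_{11}}|\rho|e^{-2\varphi}}\Big),\qquad t'=\min\Big(1,\frac{\mu^{3/2}}{2\|m_1\|}\Big).$$
These depend continuously on the parameters, and $m_1$ is real. Consider the system
\begin{equation}\label{system}
\begin{aligned}
\Res_{R_j}\sigma&=t\rho(R_j)\Res_{R_j}\Theta&&\text{for }\Im R_j>0,\\
\tilde\eta_j&=0&&\text{for }R_j\in\R,\\
m&=t'm_1 .
\end{aligned}
\end{equation}

\emph{Step 1: the system has a solution.}
At regular points inside $\Gamma$,
\begin{equation}\label{trho}
t\rho\,(\Theta-1)=\cO(\mu^3e^{2\varphi}).
\end{equation}
In $\Omega_{11}$ this follows from the definition of $t$ and Proposition \ref{theta}a). Elsewhere it follows from Proposition \ref{theta}b), since $E\gg Q$. By Lemma \ref{sigma}, the system thus has the form
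$$\eta_j^2+\cO(\mu^{5/2})=0,\qquad\eta_j+\cO(\mu^2)=0,\qquad m-t'm_1=0,$$
with $\|t'm_1\|\leq\frac12\mu^{3/2}$. The parameter set \eqref{box} is a product of discs, intervals and a cube. On the boundary of each factor, the leading term of the corresponding equation strictly dominates the remainder. The Brouwer degree therefore equals that of the product of the maps $\eta_j\mapsto\eta_j^2$ on the discs with the identity on the other factors. This is a power of $2$, so a solution exists. We fix one.

\emph{Step 2: $t=t'=1$.}
By \eqref{system}, conjugation symmetry and Lemma \ref{sigma}c), the function
$$g=\sigma-\rho-t\rho\,(\Theta-1)$$
is holomorphic inside $\Gamma$. Hence
$$g=\mathcal C[g]=\mathcal C\big[\sigma(1-1/\Theta)-t\rho\,(\Theta-1)\big],$$
and $|g|\leq e^{-E/3}$ on $\Omega_9$. Lemma \ref{sigma}a) and \eqref{trho} now give $\rho-m=\cO(\mu^2e^{2\varphi})$ at regular points of $\Omega_9$. The maximum principle extends this to the discs around the zeros, on which $\varphi$ varies by $o(1)$.

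By Lemma \ref{fock}, $\|m_1\|\lesssim\mu^2$. So $t'=1$ and $m=m_1$. On $\Omega_{11}$ it follows that
$$\rho=\chi(\rho-m)-\Pi_2\big(\chi(\rho-m)\big).$$
The set $\Omega_{11}$ has distance at least $M\geq\varrho$ from $\supp\bar\partial\chi$. By Lemma \ref{fock}, $\rho e^{-2\varphi}$ is negligible there. So $t=1$.

\emph{Step 3: $\sigma=\rho\Theta$.}
We now have $g=\sigma-\rho\Theta$. By the jump formula for $\mathcal C$, the function $g/\Theta=\sigma/\Theta-\rho$ extends holomorphically from a neighborhood of $\Gamma$ to the exterior of $\Gamma$, and vanishes at infinity. Suppose $g\not\equiv0$, and move $\Gamma$ slightly so that it avoids the zeros of $g$. Along this curve the winding number of $g$ is at least $0$, while that of $g/\Theta$ is at most $-1$. But $\Theta$ has winding number $0$, by Proposition \ref{theta}b). This contradiction shows that $g=0$.

\emph{Step 4: the estimate.}
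At regular points inside $\Gamma$ we conclude that
$$|\fs_{V+W}|\leq2|U_p|^{2d_p}|\det\mathsf M'|\leq4e^{r^{n-1}}|\rho|\,|F\Theta| .$$
Proposition \ref{theta}c) and the maximum principle in the small discs give the claim for $R\in\Omega_9$. The remaining points of the half-circle $|R|=r_0$ have $\Re R\leq2L$. There \eqref{trivial} gives the bound $Cr_0^{n-1}L=Cr^{-3\beta}r_0^n$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}
Put $\kappa=\beta/3$. The functions of Gevrey order $(1-\beta/2)^{-1}$ with support in the interior of $X$ are dense in $C_X^\infty$. Let $V$ be one of them. After a translation and a dilation, $\supp V\subset\{|x|\leq1-3\delta\}$, and $X$ is centered at $0$ with radius greater than $1$. The dilation multiplies all resonances by a fixed constant.

Choose $r$ so that $r_0=et$. By Theorem \ref{small} and \eqref{count},
$$N_{V+W}(t)\leq Ct^{n-\beta}.$$
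Together with Theorem \ref{realize}a), this proves b).

The right side of \eqref{count} is continuous in $V'$. So the same bound, with $2C$ in place of $C$, holds in a neighborhood of $V+W$. Hence for each integer $j$, the interior of
$$\{V'\in C_X^\infty:\ N_{V'}(t)\leq t^{n-2\kappa}\text{ for some }t\geq j\}$$
is dense. Baire's theorem gives a). \qed

\appendix
\section{Partial waves and oscillating potentials}

\subsection{Proof of Lemma \ref{bessel}}\label{a1}
For $\nu\geq\frac12$, the positive zeros $j_k$ of $J_\nu$ are at least $\pi$ apart, and
$$\frac{I_{\nu+1}(R)}{I_\nu(R)}=\sum_k\frac{2R}{R^2+j_k^2};$$
see \cite[Chapter XV]{Watson}. For $j\geq0$ we have $|R^2+j^2|\geq\max(|R|,j)\max(\Re R,|j-|\Im R||)$. So the sum is $O(\log r)$. The recurrence $I_\nu/I_{\nu+1}=2(\nu+1)/R+I_{\nu+2}/I_{\nu+1}$ bounds the reciprocal by $r$. Thus $|h_l-h_{l+1}|\leq C\log r$.

The function $y=I_\nu'/I_\nu=\nu/R+I_{\nu+1}/I_\nu$ is $O(r^{C\beta})$, also on a slightly larger region. Cauchy's estimate gives $y'=O(r^{-1+C\beta})$. Bessel's equation reads
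$$y'+y^2+y/R=1+\nu^2/R^2,\qquad\text{and}\quad|1+\nu^2/R^2|\geq\Re R/|R|\geq cL/r .$$
This determines $y$ up to sign and the stated error. The sign is fixed by continuity from the positive axis. This proves a).

The bound on $h_0$ is the usual asymptotics of $I_\nu$ at fixed order. The first claim of c) follows from \eqref{factorial}. For the remaining claims we use a variant of Kapteyn's inequality. The identity
$$\int_Se^{Rx\cdot\omega}Y(\omega)\,d\omega=(2\pi)^{n/2}R^{1-n/2}I_\nu(R)Y(x)$$
extends to complex $x$ with $x\cdot x=1$. Take $Y=(x_1+ix_2)^l$ and $x=(\cosh\theta,-i\sinh\theta,0,\dots,0)$. Then
$$\tfrac12h_l\leq-L+C\log r-l\theta+\big((\Re R)^2+|R|^2\sinh^2\theta\big)^{1/2}.$$
The choice $\theta=0$ completes b). For $l\geq l_1$ and $|R|\leq4r$, the choice $\theta=l_1\Re R/(32r^2)$ gives
$$\tfrac12h_l\leq\Re R\,\big(1-l_1^2/(64r^2)\big)-L+C\log r .$$
As $Ll_1^2/r^2=r^{1-29\beta}\gg M$, this proves c). \qed

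\subsection{Proof of Lemma \ref{KV}}\label{a2}
We have $\Re(R^2+a)^{1/2}\geq\Re R$ for $a\geq0$. So Lemma \ref{bessel}a) gives, for $R\in\Omega_1$ and $l\leq l_\infty$,
\begin{equation}\label{decay}
|I_\nu(Rs)|\leq e^{-(1-s)\Re R/2}|I_\nu(R)|,\qquad\tfrac12\leq s\leq1 .
\end{equation}
It also gives $|I_\nu(Rs)|\leq2|I_\nu(R)|$ for complex $s$ with $|s-1|\leq4r^{-2}$. Green's identity bounds the $L^2$-norm of a solution of $\Delta f=R^2f$ in a ball by its Cauchy data. The modes $l>l_\infty$ are controlled by \eqref{factorial}. Therefore, if $\|\cN g\|\leq1$ and $f=e^{-L}\cE g$, then
\begin{equation}\label{waves}
\|f\|_{L^2(|x|\leq1+4r^{-2})}\leq r^C,\qquad\|f\|_{L^2(|x|\leq1-2\delta)}\leq r^Ce^{-\delta\Re R}.
\end{equation}
It follows that $\|K_V\|_\cN\leq r^Ce^{2L-2\delta\Re R}$, which is negligible for $\Re R\geq3L/\delta$. Since $\cN_p\geq e^{M/2}$, it remains to prove $\|K_V\|\leq\frac1{10}$ for $\Re R\leq3L/\delta$.

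Put $\varsigma=1-\beta/2$. In this range $\Re R=o(|R|^\varsigma)$, because $|R|\geq r_1$. The kernel of $K_V$ is
$$cR^{n-2}\int e^{Rx\cdot(\omega+\theta)}f_\theta(x)\,dx,\qquad f_\theta=(1+VG^\theta)^{-1}V,\qquad G^\theta=e^{-Rx\cdot\theta}G_0e^{Rx\cdot\theta}.$$
The operator $G^\theta$ is convolution with $e^{-R(|x|+\theta\cdot x)}|x|^{2-n}$ times a polynomial in $R|x|$. Its cut-off norm is polynomially bounded for $\Re R\geq0$ and satisfies \eqref{free} on $i\R$. By the Phragm\'en--Lindel\"of principle, it satisfies \eqref{free} in the whole half-plane.

Consider functions supported in the unit ball, with the norm $\sum_\alpha h^{|\alpha|}\alpha!^{-1/\varsigma}\|\partial^\alpha f\|_{L^2}$ for a small fixed $h$. Since $G^\theta$ commutes with derivatives, Leibniz' rule shows that $VG^\theta$ has norm $O(1/|R|)$ on this space. So $f_\theta$ is uniformly bounded in it. Integrating by parts, and writing $s=|\omega+\theta|\leq2$, we bound the kernel by
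$$C|R|^{n-2}\exp\big(s\Re R-c(s|R|)^\varsigma\big)\leq C|R|^{n-2}\exp\big(-\tfrac c2(s|R|)^\varsigma\big).$$
Schur's test gives $\|K_V\|\leq C/|R|$. \qed

\subsection{Proof of Theorem \ref{realize}}\label{a3}
Put $J=\lceil r^{0.7}\rceil$ and $\Lambda=\exp(r^{0.05})$. For every fixed $C$ and large $r$,
\begin{equation}\label{scales}
r^{CJ}\Lambda^{7p}\leq B,\qquad r^{CJ}\Lambda^{-J}\ \text{ is negligible}.
\end{equation}
We use the algebra norms $\|f\|_N=\sum_{|\alpha|\leq N}\|\partial^\alpha f\|_\infty/(\alpha!\,r^{20|\alpha|})$ for $N\leq2r$. Taking $J$ derivatives costs a factor $r^{CJ}$ and lowers $N$ by $J$.

Let $a$ be a radial cut-off, obtained by rescaling a fixed function of Gevrey order $2$. We take it supported in $||x|-1|\leq2r^{-2}$ and equal to one near the shell $\Sigma=\{||x|-1|\leq r^{-2}\}$. Then $\|a\|_{2r}\leq C$.

Let $\phi\in\R^n$ run over the nodes of the product Gauss--Hermite rule with $2J$ nodes in each coordinate, and let $w_\phi>0$ be the weights. The sum $\mathsf E=\sum_\phi w_\phi$ agrees with the standard Gaussian mean on polynomials of degree less than $4J$. The rule is invariant under $\phi\mapsto-\phi$. The lengths and mutual distances of its nodes lie between $r^{-C}$ and $r^C$.

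Consider functions $b_\phi$ supported in $\Sigma$, with $b_{-\phi}=\overline{b_\phi}$ and $\|b_\phi\|_r\leq1$. We take
$$W=W_1+e^{-2L}W_0,\qquad W_1=e^{-L}\Lambda\sum_\phi\sqrt{w_\phi}\,(a+b_\phi)\,e^{i\Lambda x\cdot\phi/|\phi|^2}.$$
Here $W_0$ is a real radial function with $|W_0|\leq r^{CJ}$, chosen in Step 2.

\emph{Step 1: the symbol expansion.}
Let $\|\cN g\|,\|\cN g'\|\leq1$. Put $f=e^{-L}\cE g$ and $\psi=f-G_VVf$, and define $f',\psi'$ in the same way from $g'$. On $\Omega_1$ the resolvents have $L^2$-norm at most one. Near $\supp a$, all four functions solve $\Delta u=R^2u$. By \eqref{waves} and interior estimates, their derivatives of order $j\leq r$ are $O(r^{C(1+j)})$ there. For $\psi-f$ and $\psi'-f'$, these bounds and the $L^2$-bound gain a factor $e^{-\delta L}$.

The resolvent identity gives
$$g'\cdot(K_{V+W}-K_V)g=e^{2L}\int\psi'\,(W-WG_{V+W}W)\psi .$$
Up to an error $\cO(e^{-L})$, this equals
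$$\int W_0\psi\psi'+e^{2L}\int\psi'(W_1-W_1G_VW_1)\psi .$$
Integrating by parts $\lfloor r/2\rfloor$ times shows that $\int W_1\psi\psi'=O(e^{-r})$. In the same way $G_0W_1\psi=O(e^{-r})$ on $\supp V$. Since $G_V=G_0-G_0T_VG_0$, we may replace $G_V$ by $G_0$.

The Fourier transform of $(a+b_\phi)\psi$ has $L^2$-norm $O(e^{-r})$ on $|\zeta|\geq\Lambda^{1/2}$. So only the pairs $(\phi,-\phi)$ contribute to the second order term. For such a pair, $\Lambda^2G_0$ acts by the symbol
$$\frac{|\phi|^2}{1+2\Lambda^{-1}\phi\cdot\zeta+\Lambda^{-2}|\phi|^2(|\zeta|^2+R^2)}=\sum_{j\geq0}\Lambda^{-j}q_j(\phi,\zeta).$$
The polynomial $q_j$ has degree $j+2$ in $\phi$ and degree $j$ in $(\zeta,R)$, and it is even in $R$. For $|\zeta|\leq\Lambda^{1/2}$, the terms with $j>J$ sum to at most $(r^C(1+|\zeta|)/\Lambda)^J$. By \eqref{scales}, up to a negligible error,
\begin{equation}\label{born}
g'\cdot(K_{V+W}-K_V)g=\int W_0ff'-\sum_{j\leq J}\Lambda^{-j}\,\mathsf E\int(a+b_{-\phi})f'\,q_j(\phi,-i\nabla)\big((a+b_\phi)f\big).
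\end{equation}
Write the last term, with its sign, as $\mathcal Q_0+\mathcal Q_1(b)+\mathcal Q_2(b)$ according to its degree in $b$. Since $q_j(\phi,-\zeta)=q_j(-\phi,\zeta)$, these forms are symmetric and have real coefficients.

\emph{Step 2: cancelling $\mathcal Q_0$ on $H_p$.}
The quadrature is exact for $q_j$, so $\mathcal Q_0$ is rotation invariant. For $l=p$, put $u(s)=s^{1/2}I_\nu(Rs)/I_\nu(R)$. Then $u''=(R^2+\mathsf q)u$, where $\mathsf q=(\nu^2-\frac14)/s^2$. Use this equation to eliminate higher derivatives of $u$, and integrate the terms $uu'$ by parts. We find that $\mathcal Q_0$ acts on $H_p$ by
$$U_p^2\sum_{i\leq J}R^{2i}\int F_iu^2\,ds .$$
The $F_i$ are real, independent of $R$ and supported in $\supp a$. Their derivatives up to order $3J$ are $O(r^{CJ})$.

The square of $u$ satisfies $(u^2)'''=4(R^2+\mathsf q)(u^2)'+2\mathsf q'u^2$. Define
$$\mathcal R h=\tfrac14h''-\mathsf qh+\tfrac12\mathsf q'\int_s^\infty h .$$
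Let $\chi_0$ be a fixed smooth function, equal to $0$ for $s\leq1-2\delta$ and to $1$ for $s\geq1-\delta$. Multiply the equation for $u^2$ by $\chi_0\int_s^\infty h$ and integrate by parts. For $h$ vanishing on $s>1+2r^{-2}$, this gives
$$R^2\int\chi_0hu^2=\int\chi_0(\mathcal Rh)u^2+O\big(r^Ce^{-\delta L}\|h\|_{C^2[1/2,2]}\big).$$
The error consists of the terms containing derivatives of $\chi_0$, and is estimated by \eqref{decay}.

Put $W_0=-\chi_0\sum_{i\leq J}\mathcal R^iF_i$. Its derivatives of any fixed order are $O(r^{CJ})$. On $H_p\oplus H'$, define $\mathsf T$ by letting $U\mathsf TU$ be the matrix of the form $\int W_0ff'+\mathcal Q_0$. Then $\|\mathsf T\|\leq r^{CJ}$ by \eqref{decay}. Iterating the last display shows that $\mathsf T$ is negligible on $H_p$.

\emph{Step 3: the target form.}
For real functions $c=(c_\alpha)_{|\alpha|\leq J}$ supported in $\Sigma$, put
$$[c]=\sum_\alpha\Lambda^{-|\alpha|}\int c_\alpha\,(f'\partial^\alpha f+f\partial^\alpha f').$$
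Consider a real symmetric differential form supported in $\Sigma$, polynomial in $R^2$, of total order at most $J$ in derivatives and $R$. It can be written as $[c]$ with $c$ independent of $R$: move all derivatives to $f$, replace $R^{2i}f$ by $\Delta^if$, and symmetrize. In particular $\mathcal Q_2(b)=[\mathcal B(b,b)]$ for a real bilinear map $\mathcal B$ with
$$\|\mathcal B(b,\tilde b)\|_{N-J}\leq r^{CJ}\|b\|_N\|\tilde b\|_N .$$
No positive power of $\Lambda$ appears, because the term carrying $\Lambda^{-j}$ has order at most $j$.

Let $\theta$ be a real even Schwartz function whose Fourier transform has compact support and equals one near $0$. Let $a_1$ be a cut-off of the same kind as $a$, supported in $\Sigma$, with $a_1(1)=1$. Put $\theta_1(s)=a_1(s)r^4\theta(r^4(s-1))$. If $h$ is holomorphic and bounded by $C$ on $|s-1|\leq4r^{-2}$, then the Fourier transform of $a_1h$ is $O(\exp(-c|\zeta|^{1/2}/r))$. So $\int\theta_1h=h(1)+O(e^{-cr})$.

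Let $P$ act in the angular variables, and apply this to each pair of partial waves. Up to a negligible error,
$$\int\theta_1(|x|)\,f'\,P(z)f\,dx=g'\cdot UP(z)Ug .$$
The left side has total order at most $7p$. It equals $[c^P]$, where $c^P$ is linear in $P$ and $\|c^P\|_{2r}\leq r^{CJ}\Lambda^{7p}B^{-1}$.

\emph{Step 4: inverting the expansion.}
On solutions of $\Delta f=R^2f$, the operator $q_j(\phi,-i\nabla)$ acts as $|\phi|^2(2i\phi\cdot\nabla)^j$. As $a=1$ near $\Sigma$, we get $\mathcal Q_1(b)=[\mathcal Lb]$, where
$$(\mathcal Lb)_\alpha=-(2i)^{|\alpha|}\frac{|\alpha|!}{\alpha!}\,\mathsf E\big(|\phi|^2\phi^\alpha b_{-\phi}\big).$$
Let $\pi_\alpha$ be the polynomial of degree at most $J$ with $\mathsf E(\pi_\alpha\phi^\gamma)=\delta_{\alpha\gamma}$ for $|\gamma|\leq J$. It is the sum of the orthonormal Hermite polynomials of degree at most $J$, each multiplied by its own coefficient of $\phi^\alpha$. Hence it has the parity of $|\alpha|$ and is $O(r^{CJ})$ at the nodes. So
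$$(\mathcal Sc)_{-\phi}=-|\phi|^{-2}\sum_\alpha(2i)^{-|\alpha|}\frac{\alpha!}{|\alpha|!}\,\pi_\alpha(\phi)\,c_\alpha$$
is a right inverse of $\mathcal L$, of norm $r^{CJ}$. Its values satisfy $b_{-\phi}=\overline{b_\phi}$.

Starting from $b^{(0)}=0$, put $b^{(j+1)}=\mathcal S(c^P-\mathcal B(b^{(j)},b^{(j)}))$. By \eqref{scales}, $c^P$ is smaller than every fixed power of $r^{-J}$. Induction gives
$$\|b^{(j+1)}-b^{(j)}\|_{2r-jJ}\leq r^{-C(j+1)J}$$
with $C$ as large as we wish. Stop after $\lceil r^{0.1}\rceil$ steps. Fewer than $r$ derivatives have been lost, and $\mathcal Q_1(b)+\mathcal Q_2(b)-[c^P]$ is negligible. By \eqref{born},
$$K_{V+W}=K_V+U(\mathsf T+P)U\quad\text{on }H_p\oplus H',$$
up to an error negligible in $\|\cdot\|_\cN$.

The potential $W$ is real and smooth, and depends polynomially on $P$. Each of its $C^N$-norms is $\cO(e^{-L})$, which proves a). If $C_0$ is large, then by \eqref{factorial} the blocks of $K_{V+W}$ involving $l>l_\infty$ have trace norm at most $e^{-r}$. Let $\mathsf M$ be the Schur complement of $\mathsf J+K_{V+W}$ on $H_p\oplus H'$. It satisfies b) and c). \qed

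\end{document}
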